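\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nh}{\widehat{\mathfrak n}}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
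\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Euler characteristics of Igusa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Igusa's genus formula to Igusa varieties of arbitrary dimension. For a PEL Shimura variety of type A or C with good reduction at $p$, we express as a Plancherel integral the Euler characteristic of every central leaf with coefficients in every local system arising from the Igusa tower. Suppose that the group is split at $p$ and, in type C, that $1/2$ is not a slope. Then wild ramification enters only through a factor $p^{\Sw}$ in the integrand, where $\Sw$ is a Swan conductor of the local Langlands parameter. In this case we also determine the order of growth of the Euler characteristic in the tower.
\end{abstract}
\maketitle

\section*{Introduction}

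Let $S$ be the modular curve over $\overline{\F}_p$ of some level $n_0\geq3$ prime to $p$, and let $S_\C$ be the corresponding complex curve. Trivializing the \'etale part of the $p^n$-torsion gives a cover $\Ig_n$ of the ordinary locus, of degree $(p-1)p^{n-1}$. Igusa \cite{Ig} computed its genus (see also \cite[12.9]{KM}). His result amounts to the equality
\begin{equation}\label{igusa}
\chi_c(\Ig_n)=\tfrac12\,\chi(S_\C)\,(p-1)(p^{2n-1}+1).
\end{equation}
The right-hand side grows faster than the degree because of wild ramification at the supersingular points.

Harris--Taylor \cite{HT} and Mantovan \cite{Ma} constructed similar towers over central leaves of PEL Shimura varieties. This raises the problem of finding the analogue of \eqref{igusa} in higher dimension.

For leaves of dimension zero the answer is a mass formula, as in \cite{Ek}. The ramification of such towers over a one-dimensional base was studied by Gross \cite{Gr}, Chai \cite{Ch}, Kramer-Miller \cite{Kr} and Bhatnagar \cite{Bh}. In higher dimension, however, the Euler characteristic also depends on ramification in higher codimension. In another direction, Shin \cite{Sh1,Sh2} proved a trace formula for sufficiently contracting Hecke operators on Igusa varieties. Formulas of this kind have been used to relate the cohomology of Igusa varieties to that of certain compact unitary Shimura varieties \cite{HT,Sh3}, and to compute $H^0$ \cite{KS}. To our knowledge, no analogue of \eqref{igusa} was known even for the ordinary locus of the Siegel threefold.

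Theorem \ref{T:main} solves the problem for all central leaves and all levels, for all PEL data of type A or C which are unramified at $p$. For the ordinary locus of the Siegel variety of genus $g$, where $\Ig_n$ has Galois group $\GL_g(\Z/p^n)$, it gives
\[
\chi_c(\Ig_n)=\chi(S_\C)\prod_{i=1}^g\frac{1+p^i}{2}\cdot
\int \dim\big(\sigma^{1+p^nM_g(\Z_p)}\big)\;p^{\,\Sw(\rec\sigma)+\Sw(\Lambda^2\rec\sigma)}\,d\mu(\sigma).
\]
Here $\mu$ is the Plancherel measure of $\GL_g(\Q_p)$, and $\rec\sigma$ is the Langlands parameter of $\sigma$. Without the power of $p$, the integral would be the degree of the cover. Thus the wild ramification of the Igusa tower in characteristic $p$ is measured by the wild ramification of representations of the Weil group of $\Q_p$.

A formula of the same shape holds whenever the group is split at $p$, provided that in type C there is no slope $1/2$. It implies that the Euler characteristic never vanishes, and it gives the order of growth in the tower (Corollary \ref{C:growth}). In the remaining cases our answer is a Plancherel integral involving the stable transfer of a test function. We do not claim an expression in terms of Langlands parameters there.

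The proof has a global part and a local part. Shin's formula does not apply to the identity operator, so we multiply it by the $n$-th power of a contracting central element. We also insert an Euler--Poincar\'e function at an auxiliary prime. By tameness, this only multiplies the Euler characteristic by a nonzero constant. For large $n$ the resulting trace equals a trace on the Jacquet module of automorphic forms on a definite inner form. Both traces are exponential sums in $n$, so they agree at $n=0$, where only the identity conjugacy class contributes. The local part evaluates this contribution by means of the Bernstein center.

Several of these devices are borrowed. The comparison with Jacquet modules and the extrapolation in $n$ come from \cite{HT,Sh1,Sh3}. The use of Euler--Poincar\'e functions to remove endoscopy is due to Kottwitz \cite{Ko4}. Our local result, Proposition \ref{P:local}, is related to formulas of Opdam \cite{Op} and Bezrukavnikov--Kazhdan \cite{BK} for the Plancherel functional, and it uses a support theorem from \cite{BK}. The link between Plancherel densities and conductors is due to Shahidi \cite{Sha}; see also \cite{BHK}.

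Section 1 recalls Igusa varieties and Shin's formula. Section 2 contains the local harmonic analysis and the statement of Proposition \ref{P:local}. Section 3 treats the auxiliary prime. We state the main theorem in Section 4 and specialize it to the ordinary locus in Section 5. Sections 6 and 7 contain the proofs of Theorem \ref{T:main} and Proposition \ref{P:local}.

\section*{Notation}

We fix primes $\ell\neq p$ and an isomorphism $\overline{\Q}_\ell\simeq\C$. We write $H_c$ for the alternating sum of the compactly supported $\ell$-adic cohomology groups, and $\chi_c$ for its dimension. The Swan conductor of a Weil--Deligne representation is denoted by $\Sw$, and the dual of a finite abelian group $B$ by $B^D$.

Let $H$ be a connected reductive group over a local field $F$. Its Kottwitz sign \cite{Ko2} is $e(H)$. Haar measures on inner forms are always chosen compatibly, as in \cite[\S1]{Ko4}.

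Suppose that $F$ is non-archimedean. We set $\cH(H)=C_c^\infty(H(F))$, and we denote by $e_U$ the idempotent attached to a compact open subgroup $U$. The Plancherel measure $\mu_H$ satisfies $f(1)=\int\Tr\pi(f)\,d\mu_H(\pi)$. An element of $H(F)$ is \emph{compact} if it lies in a compact subgroup. Compact elements form an open and closed subset. A function in $\cH(H)$ supported on this subset is a finite sum of functions supported on compact open subgroups.

When the derived group is simply connected, the centralizer $H_\gamma$ of a semisimple element is connected. For a semisimple element $\gamma_0$ of the quasi-split inner form we then put
\[
SO_{\gamma_0}(f)=\sum_\gamma e(H_\gamma)\,O_\gamma(f).
\]
Here $O_\gamma$ is the orbital integral, and $\gamma$ runs over the conjugacy classes in $H(F)$ which are geometrically conjugate to $\gamma_0$. We use the same notation over the finite adeles.

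\section{Igusa varieties}

\begin{Emp}\label{E:shimura}
{\bf Shimura varieties.} (a) Fix a PEL datum of type A or C which is unramified at $p$, as in \cite[\S5]{Ko5}. Let $V$ be the underlying $\Q$-vector space and $G$ the group of similitudes. Then $G$ is connected, has simply connected derived group, and has a reductive model over $\Z_p$. Let $X$ be the Hermitian symmetric space of the datum, $d$ its complex dimension, and $X^\vee$ its compact dual.

(b) Let $K^p\subseteq G(\A_f^p)$ be a compact open subgroup. We assume that it stabilizes a lattice $\Lambda\subseteq V\otimes\A_f^p$ and acts trivially on $\Lambda/n_0\Lambda$, for some $n_0\geq3$ prime to $p$. Put $K=K^pG(\Z_p)$. Let $S$ and $S_\C$ be the fibers over $\overline{\F}_p$ and $\C$ of the moduli space of level $K$. By \cite[\S8]{Ko5}, $S_\C$ consists of $\kappa:=|\ker^1(\Q,G)|$ copies of $G(\Q)\backslash X\times G(\A_f)/K$. We set
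\[
\fm:=\chi(S_\C)/\chi(X^\vee).
\]
\end{Emp}

\begin{Emp}\label{E:leaves}
{\bf Central leaves.} (a) Let $\Sigma$ be the $p$-divisible group, with its PEL structure, of a point of $S(\overline{\F}_p)$. Polarizations are considered up to scalars. The \emph{central leaf} $C\subseteq S$ is the locally closed subvariety where the $p$-divisible group is geometrically isomorphic to $\Sigma$. Let $J$ be the $\Q_p$-group of self-quasi-isogenies of $\Sigma$. Then $\Gamma:=\Aut(\Sigma)$ is a compact open subgroup of $J(\Q_p)$.

(b) Trivializations of the $p$-divisible group form a pro-\'etale $\Gamma$-torsor over the perfection of $C$. Its total space is the \emph{Igusa variety}. It depends only on the isogeny class of $\Sigma$, and it is the perfection of the tower of \cite{Ma}; see \cite[\S4.3]{CS1} and \cite[\S2.3]{CS2}. Passing to the limit over all levels, we get a virtual admissible representation $H_c(\Ig)$ of $G(\A_f^p)\times J(\Q_p)$.

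(c) A smooth finite-dimensional representation $\rho$ of $\Gamma$ defines a local system $\cL_\rho$ on $C$. Let $\phi_\rho\in\cH(J)$ be the extension by zero of $\vol(\Gamma)^{-1}\Tr\rho$. Then $\Tr\sigma(\phi_\rho)=\dim(\sigma\otimes\rho)^\Gamma$ for every admissible $\sigma$, and
\[
\chi_c(C,\cL_\rho)=\Tr(e_{K^p}\phi_\rho\mid H_c(\Ig)).
\]
If $\rho$ is the regular representation of a finite quotient of $\Gamma$, this is the Euler characteristic of the corresponding cover of $C$.
\end{Emp}

\begin{Emp}\label{E:contr}
{\bf Contracting elements.} (a) The group $J$ is an inner form of the centralizer $M\subseteq G_{\Q_p}$ of the Newton cocharacter $\nu$. We may assume that $M$ is a Levi subgroup defined over $\Z_p$. We give $G(\Z_p)$ and $M(\Z_p)$ volume one, which also fixes the measure on $J(\Q_p)$.

(b) An element of $J(\Q_p)$ is \emph{acceptable} if the valuations of its eigenvalues on distinct isoclinic parts of $\Sigma$ are strictly ordered according to the slopes \cite[Def.~6.1]{Sh1}. Of the two parabolic subgroups defined by $\pm\nu$, let $P=MN$ be the one for which acceptable elements contract $N$.

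(c) Let $M^+\subseteq M(\Q_p)$ and $J^+\subseteq J(\Q_p)$ consist of the elements all of whose eigenvalues on $\Lie N$ have positive valuation. For $m\in M(\Q_p)$, let $v(m)\in\Z$ be the valuation of $\det(\Ad m\mid\Lie N)$.
\end{Emp}

\begin{Emp}\label{E:triples}
{\bf Kottwitz triples} (see \cite[\S10]{Sh1}). A \emph{Kottwitz triple} $(\gamma_0;\gamma,\delta)$ consists of a semisimple stable class $\gamma_0$ in $G(\Q)$ which is elliptic in $G(\R)$, a conjugacy class $\gamma$ in $G(\A_f^p)$, and an acceptable conjugacy class $\delta$ in $J(\Q_p)$. Both $\gamma$ and $\delta$ are required to be geometrically conjugate to $\gamma_0$.

Put $I_0=G_{\gamma_0}$. The triple has an invariant $\alpha\in\fK(I_0/\Q)^D$, where $\fK(I_0/\Q)$ is the finite group of \cite[4.6]{Ko3}. If $\alpha$ is trivial, there is an inner form $I$ of $I_0$ such that $I(\R)/\R_{>0}$ is compact and the forms of $I$ at the finite places are the centralizers of $\gamma$ and $\delta$. We put
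\[
w(\gamma_0)=\big|\ker\big(\ker^1(\Q,I_0)\to\ker^1(\Q,G)\big)\big|\cdot\vol\big(I(\Q)\backslash I(\A_f)\big).
\]
Inner forms have the same Tamagawa number \cite{Ko4}. Hence the volume is the same for all inner forms $I$ with $I(\R)/\R_{>0}$ compact.
\end{Emp}

\begin{Thm}[{Shin \cite[Lem.~6.3 and Thm.~13.1]{Sh1}}]\label{T:shin}
Let $\phi^p\in C_c^\infty(G(\A_f^p))$ and $\phi\in\cH(J)$. There is a central element $z\in J^+$ with the following property. For all large $n$, the function $\phi_n(\delta):=\phi(z^{-n}\delta)$ is supported on acceptable elements, and
\[
\Tr(\phi^p\phi_n\mid H_c(\Ig))=\kappa\sum_{(\gamma_0;\gamma,\delta),\ \alpha=1}w(\gamma_0)\,O_\gamma(\phi^p)\,O_\delta(\phi_n).
\]
\end{Thm}

In \cite{Sh1} the coefficient is written in terms of Tamagawa measures, and it equals $|\ker^1(\Q,I_0)|\vol(I(\Q)\backslash I(\A_f))$. This is $\kappa w(\gamma_0)$, because $\ker^1(\Q,Z_G)\to\ker^1(\Q,G)$ is bijective \cite[\S7]{Ko5}.

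\section{Jacquet modules and Plancherel measure}

In this section all groups are over $\Q_p$. We denote the unnormalized Jacquet module of $\pi$ by $\pi_N$.

\begin{Emp}\label{E:transfer}
{\bf Transfer.} Every $\phi\in\cH(J)$ has a \emph{transfer} $\phi^*\in\cH(M)$, that is, a function with $SO_m(\phi^*)=SO_m(\phi)$ for all semisimple $m\in M(\Q_p)$. For regular $m$ this is proved in \cite{Wa1,Ng}, and the general case follows by \cite[Prop.~2]{Ko4}. In particular, $\phi^*(1)=e(J)\phi(1)$.

Compactness of an element depends only on its geometric conjugacy class. So if $\phi$ is supported on compact elements, we may and will choose $\phi^*$ with the same property.
\end{Emp}

The next lemma is standard; compare \cite[\S3]{Sh2} and \cite[\S3]{KS}.

\begin{Lem}\label{L:ascent}
(a) Suppose that $m,m'\in M(\overline{\Q}_p)$ contract $N$, and that $m'=xmx^{-1}$ with $x\in G(\overline{\Q}_p)$. Then $x\in M(\overline{\Q}_p)$.

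(b) Let $\psi\in\cH(M)$ be supported on $M^+$. There is $f\in\cH(G)$, supported on conjugates of $M^+$, such that $O_m(f)=O_m(\psi)$ for all semisimple $m\in M^+$. For every irreducible $\pi$ we have $\Tr\pi(f)=\Tr\pi_N(p^v\psi)$.
\end{Lem}

\begin{proof}
(a) Pass to semisimple parts. After conjugating in $M$, we may assume that $m$ and $m'$ lie in one maximal torus and that their valuations are $M$-dominant rational cocharacters. These cocharacters are positive on the roots of $N$, so they are $G$-dominant. Being conjugate, they are equal. Thus $x$ centralizes a rational cocharacter whose centralizer lies in $M$.

(b) The map $G(\Q_p)\times M^+\to G(\Q_p)$, $(x,m)\mapsto x^{-1}mx$, is a submersion. By (a), its nonempty fibers are $M(\Q_p)$-orbits. Choose $a\in\cH(G)$ with integral one, and define
\[
f(x^{-1}mx)=\int_{M(\Q_p)}a(ux)\,\psi(umu^{-1})\,du,
\]
with $f=0$ outside the image. Fubini's theorem gives the equality of orbital integrals.

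On $M^+$ we have $|\det(1-\Ad m\mid\Lie G/\Lie M)|=p^{v(m)}$. Also, the characters of $\pi$ and $\pi_N$ agree at regular elements of $M^+$ \cite{Ca}. The last assertion now follows from the Weyl integration formula.
\end{proof}

\begin{Emp}\label{E:h}
{\bf Canonical lifting.} (a) Let $\overline N$ be opposite to $N$. There are arbitrarily small compact open subgroups $U\subseteq G(\Q_p)$ with an Iwahori factorization with respect to $(\overline N,M,N)$. Fix one, and put $U_M=U\cap M(\Q_p)$.

We recall Bernstein's form of Jacquet's lemma \cite[VI.9]{Re}. For every smooth representation $E$, the projection $E^U\to E_N^{U_M}$, $u\mapsto\bar u$, has a functorial section $s$. Moreover, if $\widetilde E$ is the smooth dual, the canonical pairing between $E_N$ and $\widetilde E_{\overline N}$ satisfies
\[
\langle y,\bar\lambda\rangle_N=\langle s(y),\lambda\rangle\qquad\text{for } y\in E_N^{U_M},\ \lambda\in\widetilde E^U.
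\]

(b) Let $\psi\in\cH(M)$ be bi-$U_M$-invariant. The formula $u\mapsto s(\psi\cdot\bar u)$ defines an endomorphism of the functor $E\mapsto E^U$. It is therefore given by a unique bi-$U$-invariant function $h_\psi\in\cH(G)$. Since $s$ is a section, the map $\psi\mapsto h_\psi$ is multiplicative, and $\Tr\pi(h_\psi)=\Tr\pi_N(\psi)$ for admissible $\pi$. Hence
\begin{equation}\label{h1}
h_\psi(1)=\int\Tr\pi_N(\psi)\,d\mu_G(\pi).
\end{equation}
\end{Emp}

\begin{Lem}\label{L:compact}
Let $\psi\in\cH(M)$ be supported on compact elements. Then there is $f\in\cH(G)$, supported on compact elements, such that $\Tr\pi(f)=\Tr\pi_N(\psi)$ for all irreducible $\pi$.
\end{Lem}

\begin{proof}
The complex group algebra of a finite group is spanned by idempotents. So $\psi$ is a linear combination of idempotents of $\cH(M)$. For small $U$, it follows that $h_\psi$ is a linear combination of idempotents of $\cH(G)$.

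By the abstract Selberg principle \cite{BB}, the orbital integrals of an idempotent vanish at non-compact regular semisimple elements. Let $f$ be the restriction of $h_\psi$ to the compact elements, extended by zero. Then $f$ and $h_\psi$ have the same regular semisimple orbital integrals, and hence the same traces.
\end{proof}

\begin{Emp}\label{E:split}
{\bf The split case.} (a) Assume that $G$ is split. For an irreducible representation $\sigma$ of $M(\Q_p)$, let $j(\sigma)$ be the scalar given by the composition of the standard intertwining operators from $P$ to its opposite and back \cite[IV.3]{Wa2}. Here $N(\Z_p)$ and $\overline N(\Z_p)$ have volume one. The function $j$ is a rational function of the cuspidal support. For $t\in\C^\times$, let $\xi_t$ be the character $m\mapsto t^{v(m)}$.

(b) We say that $\Sigma$ is \emph{of linear type} if $G$ is split over $\Q_p$ and, in type C, $1/2$ is not a slope of $\Sigma$. In this case $M$ is a product of general linear groups, and $J$ is a product of inner forms of such groups. Thus an irreducible representation $\sigma$ of either group has a Langlands parameter $\rec\sigma$ with values in $\widehat M$ \cite{HT,DKV}. Let $\nh$ be the adjoint representation of $\widehat M$ on the Lie algebra of the unipotent radical of the parabolic dual to $P$. The integer $\Sw(\nh\circ\rec\sigma)$ depends only on the Bernstein component of $\sigma$.
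\end{Emp}

We postpone the proof of the following result to Section \ref{S:local}.

\begin{Prop}\label{P:local}
Assume that $G$ is split over $\Q_p$.

(a) The limit $c(\sigma):=p^{-\dim N}\lim_{t\to0}j(\sigma\otimes\xi_t)^{-1}$ exists, is positive, and depends only on the Bernstein component of $\sigma$.

(b) If $\psi\in\cH(M)$ is supported on compact elements, then
\[
\int\Tr\pi_N(\psi)\,d\mu_G(\pi)=|(G/P)(\F_p)|\int\Tr\sigma(\psi)\,c(\sigma)\,d\mu_M(\sigma).
\]

(c) If $\Sigma$ is of linear type, then $c(\sigma)=p^{\Sw(\nh\circ\rec\sigma)}$.
\end{Prop}

\section{An auxiliary prime}

Fix a prime $q\nmid pn_0$ such that $K^p=K_qK^{pq}$, with $K_q\subseteq G(\Q_q)$ and $K^{pq}\subseteq G(\A_f^{pq})$. The following lemma is an instance of Deligne's argument on tame covers \cite{Il}.

\begin{Lem}\label{L:tame}
If $f\in\cH(G_{\Q_q})$ is supported on compact elements, then
\[
\Tr(f\,e_{K^{pq}}\,\phi_\rho\mid H_c(\Ig))=f(1)\vol(K_q)\,\chi_c(C,\cL_\rho).
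\]
\end{Lem}

\begin{proof}
For a compact open subgroup $U\subseteq G(\Q_q)$, the group $UK^{pq}$ satisfies the condition of \ref{E:shimura}(b). Let $S_U$ be the corresponding special fiber, and let $\cF$ be the extension by zero of $\cL_\rho$ from the leaf of $\Sigma$. If $U'\subseteq U$ is open and normal, then $S_{U'}\to S_U$ is an \'etale Galois cover with group $U/U'$. We claim that every $h\neq1$ in $U/U'$ has trace zero on $H_c(S_{U'},\cF)$.

Suppose first that the order of $h$ is not a power of $p$. Then some power of $h$ has order prime to $p$ and acts without fixed points. So the trace vanishes by the Deligne--Lusztig formula with coefficients \cite[Cor.~5.10]{Va}.

Now suppose that the order of $h$ is a power of $p$. A lattice as in \ref{E:shimura}(b) gives a polarized abelian scheme $A$ over $S_U$ with constant $n_0$-torsion. For large $r$, the cover trivializing $A[q^r]$ also splits $S_{U'}$. By Zarhin's trick, $(A\times A^\vee)^4$ defines a morphism from $S_U$ to a Siegel variety of level $n_0$. The Siegel variety has a smooth toroidal compactification, along whose normal crossings boundary the $q^r$-torsion is tamely ramified \cite[Ch.~IV]{FC}. By Abhyankar's lemma, the local monodromy groups of the $q^r$-torsion at all points of this compactification have order prime to $p$.

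Choose a normal compactification of $S_U$ which maps to this toroidal compactification, and normalize it in $S_{U'}$. On the resulting proper variety, all stabilizers in $U/U'$ have order prime to $p$. So $h$ has no fixed points there, and the claim follows from the Lefschetz--Verdier formula.

By linearity we may assume that $f$ is supported on $U$ and bi-$U'$-invariant. By the claim, its trace is $f(1)\vol(U')\chi_c(S_{U'},\cF)$. Taking for $f$ the characteristic function of $U$, we see that $\vol(U)\chi_c(S_U,\cF)$ is independent of $U$. This proves the lemma.
\end{proof}

\begin{Emp}\label{E:inner}
{\bf A definite inner form.} (a) The map $H^1(\Q,G_{\rm ad})\to\bigoplus_{u\neq q}H^1(\Q_u,G_{\rm ad})$ is surjective, by \cite[Thm.~1.2 and Prop.~2.6]{Ko3}. Hence $G$ has an inner form $G'$ such that $G'(\A_f^q)=G(\A_f^q)$ and $G'_{\rm ad}(\R)$ is compact. The group $G'(\R)$ is the product of $\R_{>0}$ and a connected compact group. In particular, geometrically conjugate elements of $G'(\R)$ are conjugate.

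(b) The subgroup $G'(\Q)\subseteq G'(\A_f)$ is discrete and cocompact. So the space $\cA$ of locally constant functions on $G'(\Q)\backslash G'(\A_f)$ is a semisimple admissible representation. For $f'\in C_c^\infty(G'(\A_f))$ we have
\begin{equation}\label{selberg}
\Tr(f'\mid\cA)=\sum_{\gamma'}\vol\big(G'_{\gamma'}(\Q)\backslash G'_{\gamma'}(\A_f)\big)\,O_{\gamma'}(f'),
\end{equation}
where $\gamma'$ runs over the conjugacy classes of $G'(\Q)$.

(c) The compact dual $X^\vee$ is homogeneous under $G'(\R)$, with the same stabilizer as $X$. The Euler densities of $X$ and $X^\vee$ differ by the sign $(-1)^d$. Therefore Harder's Gauss--Bonnet theorem \cite{Ha} gives
\[
\chi(S_\C)=(-1)^d\chi(X^\vee)\,\kappa\,\frac{\vol(G(\Q)\R_{>0}\backslash G(\A))}{\vol(K)\vol(G'(\R)/\R_{>0})}.
\]
Since $G$ and $G'$ have the same Tamagawa number, we get
\begin{equation}\label{mass}
\fm=(-1)^d\kappa\,\vol\big(G'(\Q)\backslash G'(\A_f)\big)/\vol(K).
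\end{equation}
\end{Emp}

\begin{Emp}\label{E:EP}
{\bf Euler--Poincar\'e functions.} Let $H$ be $G$ or $G'$, regarded over $\Q_q$, and let $A_H$ be its maximal split central torus. Pull back the Euler--Poincar\'e function of $H/A_H$ \cite[\S2]{Ko4} to $H(\Q_q)$. Multiply it by the characteristic function of the subgroup on which all $\Q_q$-rational characters have absolute value one. The resulting function $f^H$ is supported on compact elements, and it has the following properties.

(a) For semisimple $\gamma$, we have $O_\gamma(f^H)=0$ unless $\gamma$ is compact and elliptic. If it is, then $O_\gamma(f^H)=1$ with respect to the Euler--Poincar\'e measure on $H_\gamma/A_H$ \cite[Thm.~2]{Ko4}.

(b) The number $e(H_\gamma)O_\gamma(f^H)$, computed with compatible positive measures, depends only on the geometric conjugacy class of $\gamma$, and not on $H$. Indeed, the absolute values of Euler--Poincar\'e measures on inner forms are compatible, and their signs vary as the Kottwitz signs do \cite[Thm.~1]{Ko4}.

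(c) We have $f^{G'}(1)=(-1)^df^G(1)\neq0$. This follows from (a) and (b) for $\gamma=1$, because the product formula \cite{Ko2} gives $e(G_{\Q_q})e(G'_{\Q_q})=e(G_\R)e(G'_\R)=(-1)^d$.
\end{Emp}

\section{Main result}

Recall that $\fm=\chi(S_\C)/\chi(X^\vee)$, and that the measures were fixed in \ref{E:contr}(a).

\begin{Thm}\label{T:main}
Let $C\subseteq S$ be the central leaf of $\Sigma$, and let $\rho$ be a smooth finite-dimensional representation of $\Gamma=\Aut(\Sigma)$.

(a) We have
\[
\chi_c(C,\cL_\rho)=\fm\int\Tr\pi_N(\phi_\rho^*)\,d\mu_G(\pi).
\]

(b) If $G$ is split over $\Q_p$, then
\[
\chi_c(C,\cL_\rho)=\fm\,|(G/P)(\F_p)|\int\Tr\sigma(\phi_\rho^*)\,c(\sigma)\,d\mu_M(\sigma).
\]

(c) If $\Sigma$ is of linear type, then
\[
\chi_c(C,\cL_\rho)=e(J)\,\fm\,|(G/P)(\F_p)|\int\dim(\sigma\otimes\rho)^\Gamma\;p^{\Sw(\nh\circ\rec\sigma)}\,d\mu_J(\sigma).
\]
\end{Thm}

Let $\Gamma_n\subseteq\Gamma$ be the kernel of the action on $\Sigma[p^n]$, and let $C_n\to C$ be the corresponding cover. Its degree is of order $p^{n\dim M}$. The next result says that wild ramification multiplies this by a factor of order $p^{n\dim N}$.

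\begin{Cor}\label{C:growth}
Assume that $\Sigma$ is of linear type.

(a) For every $\rho\neq0$, the integer $\chi_c(C,\cL_\rho)$ is nonzero and has sign $(-1)^de(J)$.

(b) There are constants $c_1,c_2>0$ such that for all $n$ we have
\[
c_1\,p^{n\dim P}\leq|\chi_c(C_n)|\leq c_2\,p^{n\dim P}.
\]
\end{Cor}

\begin{proof}
(a) The integral in Theorem \ref{T:main}(c) is at least $\phi_\rho(1)>0$. The sign of $\fm$ is given by \eqref{mass}.

(b) By (a), we may assume that $n$ is large. Write $J(\Q_p)=\prod_i\GL_{m_i}(D_i)$, and put $J_n=\prod_i(1+p^nM_{m_i}(\mathcal O_{D_i}))$. There is an integer $a$ with $J_{n+a}\subseteq\Gamma_n\subseteq J_{n-a}$ for all large $n$. So it is enough to estimate
\[
\int\dim(\sigma^{J_n})\,p^{\Sw(\nh\circ\rec\sigma)}\,d\mu_J(\sigma).
\]
Without the power of $p$, this integral equals $\vol(J_n)^{-1}$, which is of order $p^{n\dim M}$.

If $\sigma^{J_n}\neq0$, then all ramification breaks of $\rec\sigma$ are at most $n$, since the correspondence preserves depth \cite{ABPS}. Hence $\Sw(\nh\circ\rec\sigma)\leq n\dim N$, which gives the upper bound.

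For the lower bound, let $\lambda$ be the algebraic character $\det(\Ad\mid\Lie N)$ of $J$. Regarded as a central cocharacter of $\widehat M$, it gives a decomposition $\nh=\bigoplus_{k>0}\nh_k$. Let $\eta$ run over the characters of $\Q_p^\times/p^\Z(1+p^n\Z_p)$. Twisting $\sigma$ by $\eta\circ\lambda$ preserves $\mu_J$ and $\dim\sigma^{J_n}$, and it twists $\nh_k\circ\rec\sigma$ by $\eta^k$.

Let $Y$ be an irreducible constituent of $\nh_k\circ\rec\sigma$, and let $r>0$ be an integer. Suppose that $Y\otimes\eta_1^k$ and $Y\otimes\eta_2^k$ both have break less than $n-r$. Then so does $(\eta_1/\eta_2)^k$, since it occurs in the tensor product of the first with the dual of the second. Thus the proportion of $\eta$ for which $Y\otimes\eta^k$ has break less than $n-r$ is $O(p^{-r})$, uniformly in $n$ and $\sigma$. There are at most $\dim N$ constituents $Y$. So for a suitable fixed $r$, at least half of the twists of each $\sigma$ have Swan conductor at least $(n-r)\dim N$. Averaging over $\eta$ gives the lower bound.
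\end{proof}

\section{The case of the ordinary locus}

\begin{Emp}
{\bf Siegel varieties.} Let $G=\GSp_{2g}$, and let $K^p$ be the principal congruence subgroup of level $n_0$. Then $\chi(X^\vee)=2^g$, and by \cite{Ha} we have
\[
\chi(S_\C)=|\GSp_{2g}(\Z/n_0)|\prod_{i=1}^g\zeta(1-2i).
\]
The ordinary locus $S^{\rm ord}$ is a central leaf of linear type. Here $J=M=\GL_g\times\mathbb G_m$, where the first factor acts on the \'etale part and the second is the similitude factor. Also, $\Gamma=M(\Z_p)$ and $|(G/P)(\F_p)|=\prod_{i=1}^g(1+p^i)$. Up to duality, $\nh$ is the sum of the standard representation of $\GL_g$ and its exterior square. So Theorem \ref{T:main}(c) takes the following form.
\end{Emp}

\begin{Cor}\label{C:ord}
For every smooth finite-dimensional representation $\rho$ of $\GL_g(\Z_p)$ we have
\begin{multline*}
\chi_c(S^{\rm ord},\cL_\rho)=\chi(S_\C)\prod_{i=1}^g\frac{1+p^i}{2}\\
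\times\int\dim(\sigma\otimes\rho)^{\GL_g(\Z_p)}\,p^{\Sw(\rec\sigma)+\Sw(\Lambda^2\rec\sigma)}\,d\mu_{\GL_g}(\sigma).
\end{multline*}
\end{Cor}

The regular representation of $\GL_g(\Z/p^n)$ gives the formula of the introduction.

\begin{Emp}
{\bf Examples.} (a) Suppose that $\rho$ factors through $\GL_g(\F_p)$. Then only representations of depth zero contribute, and the integral equals $\dim\rho$. Thus $\chi_c(\Ig_1)=|\GL_g(\F_p)|\,\chi_c(S^{\rm ord})$, as it would be for a tame cover.

(b) Let $\rho=\eta\circ\det$ for a smooth character $\eta$ of $\Z_p^\times$. The contributing $\sigma$ are twists of the spherical representations, and they have total measure one. On inertia, their parameters are sums of $g$ copies of $\eta^{-1}$. Hence
\[
\chi_c(S^{\rm ord},\cL_{\eta\circ\det})=p^{\,g\Sw(\eta)+\binom g2\Sw(\eta^2)}\,\chi_c(S^{\rm ord}).
\]

(c) Let $g=1$. There are $p-1$ characters $\eta$ with $\Sw(\eta)=0$, and $(p-1)^2p^{r-1}$ with $\Sw(\eta)=r\geq1$. So the sum of $p^{\Sw(\eta)}$ over the characters of $(\Z/p^n)^\times$ is $(p-1)(p^{2n-1}+1)/(p+1)$. By (b), we recover \eqref{igusa}.
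\end{Emp}

\section{Proof of Theorem \ref{T:main}}

\begin{Emp}
{\bf Proof of Theorem \ref{T:main}(a).} Put $\phi=\phi_\rho$, and let $z$ be given by Theorem \ref{T:shin} for $\phi^p=f^Ge_{K^{pq}}$. The groups $J$ and $M$ have the same center, and $\phi_n^*(m):=\phi^*(z^{-n}m)$ is a transfer of $\phi_n$. For $n\geq1$ it is supported on $M^+$. Let $f_n\in\cH(G_{\Q_p})$ be the function attached to $\phi^*_n$ by Lemma \ref{L:ascent}(b).

\medskip
{\bf Step 1.} For semisimple $\gamma_0\in G(\Q_p)$ we have
\begin{equation}\label{atp}
SO_{\gamma_0}(f_n)=\sum_\delta e(J_\delta)\,O_\delta(\phi_n),
\end{equation}
where $\delta$ runs over the conjugacy classes in $J^+$ which are $G(\overline{\Q}_p)$-conjugate to $\gamma_0$.

\begin{proof}
By Lemma \ref{L:ascent}(a), the conjugates of $\gamma_0$ in $M(\overline{\Q}_p)$ which contract $N$ form at most one $M(\overline{\Q}_p)$-conjugacy class. If this class contains some $m\in M(\Q_p)$, both sides equal $SO_m(\phi^*_n)$.

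Otherwise both sides vanish. Indeed, $M$ is quasi-split with simply connected derived group, so every semisimple element of $J(\Q_p)$ is geometrically conjugate to an element of $M(\Q_p)$ \cite{Ko1}.
\end{proof}

{\bf Step 2. Varying the component at $q$.} Let $G^*$ be the quasi-split inner form of $G$, and let $H$ be $G$ or $G'$. Call a semisimple stable class $\gamma_0$ in $G^*(\Q)$ \emph{relevant} if it is elliptic at $q$ and at $\infty$. Fix such a class, with centralizer $I_0$. We use the following facts from \cite[\S4, Thm.~6.6, \S9 and \S10]{Ko3}.

\begin{itemize}
\item The element $\gamma_0$ is geometrically conjugate to elements of $H(\R)$ and of $H(\Q_q)$. The resulting conjugacy classes in $H(\Q_q)$ form a torsor under $\fK(I_0/\Q_q)^D$.
\item A conjugacy class in $H(\A)$ which is geometrically conjugate to $\gamma_0$ has an obstruction in $\fK(I_0/\Q)^D$. The class meets $H(\Q)$ if and only if the obstruction is trivial. In that case it contains $|\ker(\ker^1(\Q,I_0)\to\ker^1(\Q,G^*))|$ conjugacy classes of $H(\Q)$. This number is unchanged by inner twisting.
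\item Changing the component at $q$ by $x$ multiplies the obstruction by the image of $x$ under the natural map $\fK(I_0/\Q_q)^D\to\fK(I_0/\Q)^D$.
\end{itemize}

By its definition as a product of local invariants, the invariant $\alpha$ of \ref{E:triples} also has the third property.

The map $\fK(I_0/\Q_q)^D\to\fK(I_0/\Q)^D$ is surjective. Indeed, $\gamma_0$ is elliptic at $q$, so the group of invariants of the local Galois group in $Z(\widehat I_0)/Z(\widehat G)$ is finite. The dual map is then an inclusion of two subgroups of this finite group. We conclude:

\smallskip
$(\dagger)$ \emph{When the components away from $q$ are fixed, the obstruction (or the invariant $\alpha$) is trivial for exactly the fraction $|\fK(I_0/\Q)|^{-1}$ of the components at $q$.}

\medskip
{\bf Step 3.} For all large $n$ we have
\begin{equation}\label{compare}
\Tr(f^Ge_{K^{pq}}\phi_n\mid H_c(\Ig))=\kappa\,\Tr(f^{G'}e_{K^{pq}}f_n\mid\cA).
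\end{equation}

\begin{proof}
Expand the left-hand side by Theorem \ref{T:shin}. By \ref{E:EP}(a), only relevant $\gamma_0$ contribute. Let $I_\infty$ be the inner form of $I_{0,\R}$ which is compact modulo its center. For a triple with $\alpha=1$, the product of the Kottwitz signs of $I$ over all places is one. So we may multiply each term by $e(I_\infty)$ and by the signs of the centralizers of $\gamma$ and $\delta$.

By \ref{E:EP}(b), the signed factor at $q$ is independent of the component at $q$. Using $(\dagger)$ and \eqref{atp}, we find that the left-hand side equals
\begin{equation}\label{stable}
\kappa\sum_{\gamma_0}\frac{w(\gamma_0)\,e(I_\infty)}{|\fK(I_0/\Q)|}\;SO_{\gamma_0}(f^G)\,SO_{\gamma_0}(e_{K^{pq}})\,SO_{\gamma_0}(f_n).
\end{equation}
Here $\gamma_0$ runs over the relevant classes which come from $G(\Q)$. We may let it run over all relevant classes. Indeed, if the product of the stable orbital integrals is nonzero, then $\gamma_0$ is geometrically conjugate to an element of $G(\A)$, and hence, by $(\dagger)$, to an element of $G(\Q)$.

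Now expand the right-hand side of \eqref{compare} by \eqref{selberg}. Again only relevant classes contribute. Group the terms according to their conjugacy classes in $G'(\A)$. By Step 2, each class with trivial obstruction occurs with coefficient $w(\gamma_0)$. By \ref{E:inner}(a), its component at $\infty$ is determined by $\gamma_0$. Inserting signs and applying $(\dagger)$ as before, we obtain \eqref{stable} with $f^{G'}$ in place of $f^G$.

Finally, the sums $SO_{\gamma_0}(f^G)$ and $SO_{\gamma_0}(f^{G'})$ both have $|\fK(I_0/\Q_q)|$ terms, and all these terms are equal by \ref{E:EP}(b).
\end{proof}

{\bf Step 4.} We have
\begin{equation}\label{zero}
\Tr(f^Ge_{K^{pq}}\phi\mid H_c(\Ig))=\kappa\,\Tr(f^{G'}e_{K^{pq}}\phi^*\mid\cA_N).
\end{equation}

\begin{proof}
By Jacquet's lemma, $\cA_N$ is an admissible representation of $G'(\A_f^p)\times M(\Q_p)$. By \eqref{compare} and Lemma \ref{L:ascent}(b), for all large $n$ we have
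\[
\Tr(f^Ge_{K^{pq}}\phi_n\mid H_c(\Ig))=\kappa\,p^{nv(z)}\,\Tr(f^{G'}e_{K^{pq}}\phi^*_n\mid\cA_N).
\]
Each trace here is the trace of $z^n\Phi$ on a fixed finite-dimensional virtual space, where $z$ is invertible and the fixed operator $\Phi$ commutes with $z$. So, as functions of $n\in\Z$, both sides are finite sums $\sum_ic_ia_i^n$ with $a_i\in\C^\times$. Two such functions which agree for all large $n$ agree for all $n$. Take $n=0$.
\end{proof}

{\bf Step 5. The identity term.} Let $f$ be the function attached to $\phi^*$ by Lemma \ref{L:compact}. The trace on the right of \eqref{zero} equals $\Tr(f^{G'}e_{K^{pq}}f\mid\cA)$, and we compute it by \eqref{selberg}.

A contributing element $\gamma'$ is compact at every finite place. Since $G'(\Q)$ is discrete in $G'(\A_f)$, it has finite order. At the primes dividing $n_0$ it is conjugate to an element which acts trivially on $\Lambda/n_0\Lambda$. As $n_0\geq3$, this forces $\gamma'=1$. Together with Lemma \ref{L:tame}, this turns \eqref{zero} into
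\[
f^G(1)\vol(K_q)\,\chi_c(C,\cL_\rho)=\kappa\,\frac{\vol(G'(\Q)\backslash G'(\A_f))}{\vol(K^{pq})}\,f^{G'}(1)\,f(1).
\]
By \ref{E:EP}(c) and \eqref{mass}, we get $\chi_c(C,\cL_\rho)=\fm f(1)$. The Plancherel formula gives $f(1)=\int\Tr\pi_N(\phi^*)\,d\mu_G(\pi)$, which proves (a). \qed
\end{Emp}

\begin{Emp}
{\bf Proof of Theorem \ref{T:main}(b) and (c).} Part (b) follows from (a) and Proposition \ref{P:local}(b).

For (c), the function $\sigma\mapsto p^{\Sw(\nh\circ\rec\sigma)}$ defines elements $c_M$ and $c_J$ of the Bernstein centers of $M$ and $J$. By Proposition \ref{P:local}(c), the integral in (b) is $(c_M*\phi^*)(1)$. The integral in (c) is $(c_J*\phi)(1)$.

An irreducible tempered representation $\sigma^*$ of $M(\Q_p)$ is induced from a discrete series representation of a Levi subgroup $L$. Let $\phi'\in\cH(J)$. If $L$ does not transfer to $J$, then $\Tr\sigma^*(\phi'^*)=0$. If it does, then $\Tr\sigma^*(\phi'^*)=e(J)\Tr\sigma(\phi')$, where $\sigma$ is induced from the discrete series representation given by the Jacquet--Langlands correspondence \cite{DKV}. In the second case, $c_J$ acts on $\sigma$ by the scalar $c_M(\sigma^*)$.

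Apply this to $\phi'=\phi$ and to $\phi'=c_J*\phi$. We see that $c_M*\phi^*$ and $(c_J*\phi)^*$ have the same trace on every tempered representation. Therefore
\[
(c_M*\phi^*)(1)=(c_J*\phi)^*(1)=e(J)\,(c_J*\phi)(1),
\]
which proves (c). \qed
\end{Emp}

\section{Proof of Proposition \ref{P:local}}\label{S:local}

In this section $G$ is split over $\Q_p$. We assume that $P\neq G$, since otherwise there is nothing to prove. Fix a split maximal torus $T\subseteq M$ over $\Z_p$. All Levi subgroups below contain $T$, and their groups of $\Z_p$-points have volume one.

\begin{Emp}\label{E:grading}
{\bf A grading on the Bernstein center.} (a) Let $\Omega$ be a Bernstein component of $M$, and let $\fz$ be its ring of regular functions. Twisting by $\xi_t$ gives a grading $\fz=\bigoplus_k\fz_k$, where $Q\in\fz_k$ means that $Q(\sigma\otimes\xi_t)=t^kQ(\sigma)$. We say that $\psi\in\cH(M)$ has \emph{degree $k$} if it is supported on $v^{-1}(k)$. Equivalently, $(\sigma\otimes\xi_t)(\psi)=t^k\sigma(\psi)$ for all $\sigma$ and $t$. Hence the action of $\fz_k$ on $\cH(M)$ raises degrees by $k$.

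(b) Let $(L_1,\tau)$ be a cuspidal pair in $\Omega$, and let $\Xi$ be the torus of unramified characters of $L_1(\Q_p)$. The map $\xi\mapsto(L_1,\tau\otimes\xi)$ identifies $\Omega$ with the quotient of $\Xi$ by a finite group. This group acts by automorphisms composed with translations, and it commutes with translation by $\xi_t$.

We call a function on $\Xi$ \emph{elementary} if it has the form $\xi\mapsto1-a\,\xi(l)$, with $a\in\C^\times$, $l\in L_1(\Q_p)$ and $v(l)>0$. The product of the translates of an elementary function under the finite group lies in $1+\fz_{>0}$. We call this product its \emph{norm}.
\end{Emp}

\begin{Emp}\label{E:pfa}
{\bf Proof of Proposition \ref{P:local}(a).} By the product formula \cite[IV.3]{Wa2}, the pullback of $j$ to $\Xi$ is a product of rank one factors $j_\alpha$. Here $\alpha$ runs over the reduced roots in $N$ of the split center of $L_1$.

By a theorem of Silberger (see \cite[Prop.~1.6]{He}), after replacing $\tau$ by an unramified twist, $j_\alpha^{-1}$ is a positive constant times
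\[
\frac{(1-y)(1-y^{-1})}{(1-p^{-a}y)(1-p^{-a}y^{-1})}\cdot\frac{(1+y)(1+y^{-1})}{(1+p^{-b}y)(1+p^{-b}y^{-1})},\qquad a,b\geq0.
\]
Here $y=\xi(l_\alpha)$, and the valuation of $l_\alpha\in L_1(\Q_p)$ is a positive multiple of the coroot $\alpha^\vee$. Since $\alpha$ occurs in $N$, we have $v(l_\alpha)>0$.

Multiply the numerator and the denominator by $y^2$. We find that $j^{-1}$ is a positive constant times a quotient of two products of elementary functions. An elementary function evaluated at $\xi\xi_t$ tends to $1$ as $t\to0$. This proves (a), and it shows that the constant is $p^{\dim N}c(\Omega)$. \qed
\end{Emp}

\begin{Emp}
{\bf Proof of Proposition \ref{P:local}(b).} Let $i$ and $r$ denote normalized parabolic induction and restriction. For $\psi'\in\cH(M)$ put
\[
D(\psi')=\int\Tr(r_P\pi)(\psi')\,d\mu_G(\pi).
\]
The normalization multiplies the part of degree $k$ by $p^{k/2}$. Our function $\psi$ has degree zero, so we have to compute $D(\psi)$. We will use only that it has degree zero. Thus, after applying Bernstein projectors, we may assume that $\psi$ belongs to a single component $\Omega$. The assertion then becomes
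\begin{equation}\label{goal}
D(\psi)=|(G/P)(\F_p)|\,c(\Omega)\,\psi(1).
\end{equation}
Choose $U$ as in \ref{E:h} such that $\psi$ is bi-$U_M$-invariant. All elements of $\fz*\psi$ are then bi-$U_M$-invariant.

\medskip
{\bf Step 1.} There is $k_0>0$ such that $D(\psi')=0$ for every bi-$U_M$-invariant $\psi'$ of degree at least $k_0$.

\begin{proof}
Apply \ref{E:h} to the left regular representation $E=\cH(G)$. Take the vector $e_U$ and the functional $\lambda(f)=(e_U*f)(1)$. Then $h_{\psi'}=s(\psi'\cdot\bar e_U)$, so
\[
h_{\psi'}(1)=\int_{M(\Q_p)}\psi'(m)\,\langle m\bar e_U,\bar\lambda\rangle_N\,dm.
\]
The matrix coefficient $x\mapsto\langle xe_U,\lambda\rangle=e_U(x^{-1})$ has compact support. Its asymptotics along $P$ is a function on the boundary degeneration $(G/N\times G/\overline N)/M$. The restriction of this function to $M$ is $m\mapsto\langle m\bar e_U,\bar\lambda\rangle_N$.

By \cite[Prop.~7.1]{BK} (see also \cite[Prop.~5.4.5]{SV}), the asymptotics of a compactly supported function has bounded support. This means that every regular function on the boundary degeneration is bounded on the support. The character $\det(\Ad\mid\Lie N)^{-1}$ of $M$ extends to such a regular function, and its absolute value is $p^v$. Hence $\langle m\bar e_U,\bar\lambda\rangle_N=0$ when $v(m)$ is large. Now use \eqref{h1}.
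\end{proof}

{\bf Step 2. Spectral decomposition.} For a Levi subgroup $L$, let $W_L$ be its Weyl group and $\mathcal E(L)$ its discrete series. Put $\beta_L=p^{-\dim L}|L(\F_p)|$. Let $j^G_L$ be defined as in \ref{E:split}(a), so that $j=j^G_M$. With these normalizations, Harish-Chandra's Plancherel formula \cite[Thm.~VIII.1.1]{Wa2} reads
\[
f(1)=\sum_L\frac{|W_L|}{|W_G|}\frac{\beta_G}{\beta_L}\int_{\mathcal E(L)}\Tr(i^G_L\omega)(f)\;j^G_L(\omega)^{-1}\,d\mu_L(\omega).
\]
By the geometric lemma, in the Grothendieck group we have
\[
r_P\,i_L^G\omega=\sum_{x\in W_M\backslash W_G/W_L}i^M_{M\cap{}^xL}\;r^{{}^xL}_{P\cap{}^xL}({}^x\omega).
\]
The double coset of $x$ has $|W_M||W_L|/|W_{M\cap{}^xL}|$ elements. Therefore $D=\sum_LD_L$, where
\[
D_L(\psi')=\frac{|W_{M\cap L}|}{|W_M|}\frac{\beta_G}{\beta_L}\int_{\mathcal E(L)}\Tr\big(i^M_{M\cap L}\,r^L_{P\cap L}\omega\big)(\psi')\;j^G_L(\omega)^{-1}\,d\mu_L(\omega).
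\]
For $L\subseteq M$ we have $j^G_L(\omega)=j^M_L(\omega)\,j(i^M_L\omega)$. So the Plancherel formula for $M$ gives
\begin{equation}\label{mainterm}
\sum_{L\subseteq M}D_L(\psi')=\frac{\beta_G}{\beta_M}\int\Tr\sigma(\psi')\,j(\sigma)^{-1}\,d\mu_M(\sigma).
\end{equation}

\medskip
{\bf Step 3.} There is $Q\in1+\fz_{>0}$ with the following two properties:

(i) $D_L$ vanishes on $Q\fz*\psi$ for every $L\not\subseteq M$;

(ii) $Qj^{-1}\in p^{\dim N}c(\Omega)+\fz_{>0}$.

\begin{proof}
Let $L\not\subseteq M$. If $\omega$ contributes to $D_L$ on $\fz*\psi$, then $i_L^G\omega$ has a nonzero $U$-fixed vector, by Jacquet's lemma. Such $\omega$ lie in finitely many orbits under twisting by unitary unramified characters $\eta$ of $L(\Q_p)$ \cite[Thm.~VIII.1.2]{Wa2}. So the contributing constituents of $i^M_{M\cap L}r^L_{P\cap L}\omega$ have cuspidal supports $(L_1,\tau\otimes\eta|_{L_1})$, where $(L_1,\tau)$ runs over a finite set of pairs in $\Omega$ with $L_1\subseteq M\cap L$.

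Since $L\not\subseteq M$, some root $\alpha$ of $T$ in $L$ occurs in $N$. Put $l=\alpha^\vee(p)\in T(\Q_p)$. Then $v(l)>0$. Also, $l$ lies in the derived group of $L$, so $\eta(l)=1$ for all $\eta$. Thus for each pair $(L_1,\tau)$, the norm of the elementary function $1-\xi(l)$ vanishes at all the points $(L_1,\tau\otimes\eta|_{L_1})$.

Let $Q$ be the product of these finitely many norms and of the norms of the elementary functions in the denominator of $j^{-1}$ (see \ref{E:pfa}). The first factors ensure (i), and the second ensure (ii).
\end{proof}

{\bf Step 4. Conclusion.} Write $Q=1-R$ with $R\in\fz_{>0}$, and put $Q'=1+R+\dots+R^{k_0-1}$. Then
\[
\psi=QQ'*\psi+R^{k_0}*\psi.
\]
By Step 1, $D$ vanishes on the second term. By Step 3(i) and \eqref{mainterm}, we get
\[
D(\psi)=\frac{\beta_G}{\beta_M}\int(Q'Qj^{-1})(\sigma)\,\Tr\sigma(\psi)\,d\mu_M(\sigma)=\frac{\beta_G}{\beta_M}\,\big((Q'Qj^{-1})*\psi\big)(1).
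\]
By Step 3(ii), we have $Q'Qj^{-1}\in p^{\dim N}c(\Omega)+\fz_{>0}$. Functions of positive degree vanish at $1$. Since $p^{\dim N}\beta_G/\beta_M=|(G/P)(\F_p)|$, we obtain \eqref{goal}. \qed
\end{Emp}

\begin{Emp}
{\bf Proof of Proposition \ref{P:local}(c).} Now $L_1$ is a product of general linear groups, so $\tau$ is generic. We may assume that it is unitary. Each factor $j_\alpha$ comes either from $\GL_a\times\GL_b\subseteq\GL_{a+b}$ or from $\GL_a\subseteq\operatorname{Sp}_{2a}$. Up to duality, the corresponding part of $\nh$ is the tensor product representation $r_1$ in the first case. In the second case it is the sum of the standard representation $r_1$ and the exterior square $r_2$.

Shahidi's formula \cite[Cor.~3.6]{Sha} expresses $j_\alpha^{-1}$, along the unramified twists of $\tau$, as
\[
\prod_i\gamma(is,\tau,r_i)\,\gamma(-is,\tau^\vee,r_i).
\]
The two factors are taken with respect to mutually inverse unramified additive characters. These $\gamma$-factors agree in absolute value with the Artin $\gamma$-factors of $Y=r_i\circ\rec\tau$ and its dual, by \cite{Sha,HT} for $r_1$ and by \cite{CST} for $r_2$. By the functional equation, the $i$-th term therefore has absolute value
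\[
|\gamma(is,Y)/\gamma(is+1,Y)|.
\]

Let $a(Y)$ be the Artin conductor of $Y$, and let $Y^I$ be its space of inertia invariants. We have $\gamma(s,Y)=\varepsilon(s,Y)L(1-s,Y^\vee)/L(s,Y)$. As $\operatorname{Re}s\to\pm\infty$, this is asymptotic to a nonzero constant times
\[
p^{-s(a(Y)+\dim Y^I)}=p^{-s(\dim Y+\Sw Y)}.
\]
So the absolute value of the $i$-th term tends to $p^{\dim Y+\Sw Y}$.

The direct sum of these $Y$, over all $\alpha$ and $i$, has dimension $\dim N$ and Swan conductor $\Sw(\nh\circ\rec\sigma)$. The limit of $j^{-1}$ is positive by (a), so it equals $p^{\dim N+\Sw(\nh\circ\rec\sigma)}$. \qed
\end{Emp}

\begin{thebibliography}{ABPS}

\bibitem[ABPS]{ABPS} A.-M. Aubert, P. Baum, R. Plymen and M. Solleveld, {\em Depth and the local Langlands correspondence}, in: Arbeitstagung Bonn 2013, Progr. Math. 319, 2016.

\bibitem[BK]{BK} R. Bezrukavnikov and D. Kazhdan, {\em Geometry of second adjointness for $p$-adic groups}, Represent. Theory 19 (2015).

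\bibitem[Bh]{Bh} T. Bhatnagar, {\em Local monodromy of unit root $F$-isocrystals from Shimura varieties}, arXiv:2607.10054.

\bibitem[BB]{BB} P. Blanc and J.-L. Brylinski, {\em Cyclic homology and the Selberg principle}, J. Funct. Anal. 109 (1992).

\bibitem[BHK]{BHK} C. Bushnell, G. Henniart and P. Kutzko, {\em Local Rankin--Selberg convolutions for $\GL_n$: explicit conductor formula}, J. Amer. Math. Soc. 11 (1998).

\bibitem[CS1]{CS1} A. Caraiani and P. Scholze, {\em On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem[CS2]{CS2} A. Caraiani and P. Scholze, {\em On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem[Ca]{Ca} W. Casselman, {\em Characters and Jacquet modules}, Math. Ann. 230 (1977).

\bibitem[Ch]{Ch} C.-L. Chai, {\em Local monodromy for deformations of one dimensional formal groups}, J. Reine Angew. Math. 524 (2000).

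\bibitem[CST]{CST} J. Cogdell, F. Shahidi and T.-L. Tsai, {\em Local Langlands correspondence for $\GL_n$ and the exterior and symmetric square $\varepsilon$-factors}, Duke Math. J. 166 (2017).

\bibitem[DKV]{DKV} P. Deligne, D. Kazhdan and M.-F. Vign\'eras, {\em Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[Ek]{Ek} T. Ekedahl, {\em On supersingular curves and abelian varieties}, Math. Scand. 60 (1987).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, {\em Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Gr]{Gr} B. Gross, {\em Ramification in $p$-adic Lie extensions}, Ast\'erisque 65 (1979).

\bibitem[Ha]{Ha} G. Harder, {\em A Gauss--Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).

\bibitem[HT]{HT} M. Harris and R. Taylor, {\em The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.

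\bibitem[He]{He} V. Heiermann, {\em Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).

\bibitem[Ig]{Ig} J. Igusa, {\em On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan 20 (1968).

\bibitem[Il]{Il} L. Illusie, {\em Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P. Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[KM]{KM} N. Katz and B. Mazur, {\em Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108, 1985.

\bibitem[Ko1]{Ko1} R. Kottwitz, {\em Rational conjugacy classes in reductive groups}, Duke Math. J. 49 (1982).

\bibitem[Ko2]{Ko2} R. Kottwitz, {\em Sign changes in harmonic analysis on reductive groups}, Trans. Amer. Math. Soc. 278 (1983).

\bibitem[Ko3]{Ko3} R. Kottwitz, {\em Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

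\bibitem[Ko4]{Ko4} R. Kottwitz, {\em Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[Ko5]{Ko5} R. Kottwitz, {\em Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Kr]{Kr} J. Kramer-Miller, {\em The monodromy of unit-root $F$-isocrystals with geometric origin}, Compos. Math. 158 (2022).

\bibitem[KS]{KS} A. Kret and S. W. Shin, {\em $H^0$ of Igusa varieties via automorphic forms}, arXiv:2102.10690.

\bibitem[Ng]{Ng} B. C. Ng\^o, {\em Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Op]{Op} E. Opdam, {\em A generating function for the trace of the Iwahori--Hecke algebra}, in: Studies in memory of Issai Schur, Progr. Math. 210, 2003.

\bibitem[Re]{Re} D. Renard, {\em Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, Soc. Math. France, 2010.

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, {\em Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

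\bibitem[Sha]{Sha} F. Shahidi, {\em A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).

\bibitem[Sh1]{Sh1} S. W. Shin, {\em Counting points on Igusa varieties}, Duke Math. J. 146 (2009).

\bibitem[Sh2]{Sh2} S. W. Shin, {\em A stable trace formula for Igusa varieties}, J. Inst. Math. Jussieu 9 (2010).

\bibitem[Sh3]{Sh3} S. W. Shin, {\em On the cohomology of Rapoport--Zink spaces of EL-type}, Amer. J. Math. 134 (2012).

\bibitem[Va]{Va} Y. Varshavsky, {\em Local terms for transversal intersections}, arXiv preprint, 2020.

\bibitem[Wa1]{Wa1} J.-L. Waldspurger, {\em Le lemme fondamental implique le transfert}, Compos. Math. 105 (1997).

\bibitem[Wa2]{Wa2} J.-L. Waldspurger, {\em La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\end{thebibliography}

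\end{document}
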